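\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,url}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Minimal Sampling Rates for Power Spectrum Sensing:\\ Asymptotically Optimal Sparse Rulers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A wideband receiver that needs only the power spectrum of a stationary signal may discard almost all of the Nyquist samples, as long as every lag is the distance between two retained ones. The smallest such patterns are called minimal sparse rulers, or minimum redundancy arrays. Their asymptotic size has been an open question since 1948. For $N$ lags, it was known to lie between $1.560\sqrt N$ and the value $\sqrt{3N}\approx1.732\sqrt N$ reached by Wichmann in 1963, which was conjectured to be optimal. In this paper, we show that the exact constant is the value of a continuous relaxation, in which the pattern is replaced by a measure. Together with known estimates for that relaxation, this places the constant between $1.5602$ and $1.5611$. We prove the same for unrestricted difference bases, which correspond to banded covariance matrices. For multicoset sampling with $N$ spectral bins, we show that $(1+o(1))\sqrt N$ channels are necessary and sufficient, with no arithmetic condition on $N$. All three results follow from one construction, which turns any sampling density into a sampling pattern at an asymptotically negligible cost.
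\end{abstract}

\section{Introduction}

A cognitive radio has to monitor a very wide band in order to find vacant channels, and sampling that band at the Nyquist rate is costly. Since occupancy can be decided from the power spectrum, the signal itself need not be recovered. Cohen and Eldar \cite{CE} studied the resulting savings in an analog and a digital signal model. They showed that, without any sparsity, every full spark sampler operating above half the Nyquist rate determines the power spectrum. They also pointed out that designed patterns reach lower rates, and left the best rate attainable by design outside their scope.

For samplers that select points of the Nyquist grid, that rate is governed by a covering condition: each lag must be a difference of two sampling instants \cite{AL,YTW,RLL}. The same condition defines minimum redundancy antenna arrays \cite{Moffet}. Three versions of it arise, and each is a classical problem in combinatorial number theory.

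In the first, the pattern lies in $\{0,\dots,N\}$ and must realize the lags $0,\dots,N$. We denote the least size of such a sparse ruler by $M_r(N)$. The problem of finding $\lim M_r(N)/\sqrt N$ goes back to Erd\H{o}s and G\'al \cite{EG} and is Problem 170 in \cite{Bloom}. Leech \cite{Leech} proved that the limit is at least $1.5602$, and Wichmann \cite{Wichmann} that it is at most $\sqrt3$. To our knowledge, the upper bound has not been improved since. It was conjectured to be the true value, and extensive computations agree with it \cite{Pegg}.

In the second, the pattern may extend beyond $\{0,\dots,N\}$. The least size $M_u(N)$ of such an unrestricted difference basis was introduced by R\'edei and R\'enyi \cite{RR}. Leech's lower bound applies here as well, and Bernshteyn and Tait \cite{BT} showed that it is not exactly sharp. The upper bound on $\lim M_u(N)^2/N$ was lowered from $8/3$ to about $2.639$ in \cite{Leech,Golay,GGTW}.

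In the third, lags are taken modulo $N$. The least size $M_c(N)$ of such a circular ruler is at least $\sqrt N$. Singer's difference sets \cite{Singer} and their relatives attain this bound asymptotically for special values of $N$. For general $N$, the known upper bounds come from $M_c(N)\le M_u(\lfloor N/2\rfloor)$. Whether $M_c(N)/\sqrt N\to1$ is stated as an open problem by Banakh and Gavrylkiv \cite{BG}.

A parallel line of work replaces the pattern by a nonnegative density whose autocorrelation is at least one on an interval \cite{BS}. Kravitz \cite{Kravitz}, adapting a method of \cite{CRV}, showed that this relaxation describes unrestricted patterns in which every lag occurs $g$ times, in the limit $g\to\infty$. Chen and Gu \cite{CG} recently found a nearly optimal solution of the relaxation. They note that it gives no bound on $M_r(N)$, and they show that drawing the pattern at random from their solution and then filling the holes is worse than Wichmann's construction.

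In this paper, we show that the relaxation is asymptotically exact even when each lag is required only once. Our contributions are the following. First, we give a general method for converting a density into a pattern (Theorem~\ref{thm:round}). Second, we use it to identify the asymptotic minimal rate in all three settings (Theorems~\ref{thm:r}--\ref{thm:c}). Table~\ref{tab} summarizes the outcome. In particular, Wichmann's rulers are not asymptotically optimal, and the question in \cite{BG} has a positive answer. The results are asymptotic: the construction needs very large $N$, and we claim no improvement at the sizes of present hardware.

\begin{table}[h]
\centering
\caption{Asymptotic number of samples divided by $\sqrt N$. The constants $c_r,c_u$ are defined in (\ref{eq:const}) and evaluated in Section~\ref{sec:num}.}
\label{tab}
\begin{tabular}{l|l|l}
Pattern & Previously known range & This paper\\ \hline
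Sparse ruler, $M_r$ & $1.560$ to $1.733$ & exactly $c_r$, with $1.5602<c_r<1.5611$\\
Unrestricted basis, $M_u$ & $1.560$ to $1.625$ & exactly $c_u$, with $1.5602<c_u\le c_r$\\
Circular ruler, $M_c$ & $1$ to $1.149$ & exactly $1$
\end{tabular}
\end{table}

Section~\ref{sec:model} describes the sampling models and the relaxation. Section~\ref{sec:constr} contains the construction. The minimal rates are derived in Section~\ref{sec:rate}, and the constants are evaluated in Section~\ref{sec:num}.

\section{Sampling Models and Goal}
\label{sec:model}

We write $[n]=\{0,\dots,n-1\}$, $\Z_n=\Z/n\Z$ and $A\pm A'=\{a\pm a':a\in A,\ a'\in A'\}$. As in \cite{CE}, signals are zero-mean and wide-sense stationary, there is no noise, and the correlations of the samples are known exactly. We do not assume sparsity. The recovery conditions recalled below are known \cite{AL,YTW,RLL}.

\subsection{Analog Model}

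Consider a complex signal whose power spectrum $P_x(f)$ is supported on $[0,f_{\rm Nyq})$, and divide this band into $N$ bins of width $f_s=f_{\rm Nyq}/N$. A multicoset sampler keeps the Nyquist samples whose index modulo $N$ lies in a set $A\subseteq\Z_N$. Its total rate is $|A|f_s$. Up to a known factor, the cross-spectrum of channels $a$ and $a'$ is
\begin{equation}
\sum_{k=0}^{N-1}P_x(f+kf_s)\,e^{\mathrm{j}2\pi(a-a')k/N},\qquad f\in[0,f_s).
\label{eq:cross}
\end{equation}
If $A-A=\Z_N$, an inverse DFT of (\ref{eq:cross}) recovers $P_x$. If $t\notin A-A$, then adding a small multiple of $\cos(2\pi tk/N)$ to the $k$th bin of a flat spectrum leaves (\ref{eq:cross}) unchanged. The minimal number of channels is therefore
\[
M_c(N)=\min\{|A|:A\subseteq\Z_N,\ A-A=\Z_N\}.
\]

\subsection{Digital Model}

Here the sampler keeps the Nyquist samples $x[a]$, $a\in A$, of a frame, and we wish to recover the autocorrelation $r_x[t]$ for $0\le t\le N$. The covariance matrix of the retained samples lists the values $r_x[t]$, $t\in A-A$. If $t\notin A-A$, then white noise cannot be told apart from the process with spectrum $1+\cos(t\omega)$. We distinguish two cases.

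\subsubsection{Toeplitz covariance}
The frame is $x[0],\dots,x[N]$, and its covariance is an arbitrary positive semidefinite Toeplitz matrix. The minimal number of samples is
\[
M_r(N)=\min\{|A|:A\subseteq[N+1]\subseteq A-A\}.
\]

\subsubsection{Banded covariance}
The autocorrelation vanishes beyond lag $N$, and the frame may be as long as we like. The minimal number of samples is
\[
M_u(N)=\min\{|A|:A\subseteq\Z,\ [N+1]\subseteq A-A\}.
\]

\subsection{Problem Formulation}

Our goal is to find the growth of $M_r$, $M_u$ and $M_c$ to first order. For a finite positive measure $\mu$ on $\R$, let $\mu\star\mu$ be the image of $\mu\times\mu$ under $(x,y)\mapsto x-y$. We call $\mu$ \emph{admissible} if $\mu\star\mu$ dominates Lebesgue measure on $[-1,1]$. An example is a unit mass at $0$ plus Lebesgue measure on $[0,1]$. Define
\begin{equation}
c_u=\inf\{\mu(\R):\mu\text{ admissible}\},\qquad
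c_r=\inf\{\mu(\R):\mu\text{ admissible and supported in }[0,1]\}.
\label{eq:const}
\end{equation}
The autocorrelation of a function $w$ on $\R^k$ is denoted by $R_w(z)=\int w(x+z)w(x)\,\mathrm dx$.

\section{Pattern Construction from a Sampling Density}
\label{sec:constr}

If sampling instants are drawn independently from a density, then many lags are repeated and a constant fraction is missed. To avoid this waste, we assemble the pattern from small blocks indexed by a finite set $V$. The lags are divided into $g$ classes. Each pair of blocks has just enough differences to cover one class, within the range of lags that the pair spans. The main point is that the class $J(v,v')$ covered by blocks $v$ and $v'$ can be prescribed freely for every pair. Pairs that span the same range can then be told to cover different classes.

We obtain this property first for sums of two separate families of blocks, and then for differences within a single family. Small sets of leftover lags are handled by the usual nested pattern \cite{nested}, in the following form.

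\begin{lemma}\label{lem:patch}
Let $E\subseteq[N+1]$ be a union of $s$ intervals of integers. Then $E\subseteq Z-Z$ for some $Z\subseteq[N+1]$ with $|Z|\le2\sqrt{|E|}+s+1$.
\end{lemma}
\begin{proof}
Assume that $E\ne\emptyset$ and let $h=\lceil\sqrt{|E|}\rceil$. Let $Z$ consist of $[h]$ and of every $h$th element of each interval, counting down from its largest element and including it.
\end{proof}

\subsection{Two Families of Blocks: Prescribed Sums}

We start from a set whose pairwise sums cover almost all of a group exactly once. It is the Teichm\"uller set of a Galois ring together with its negative, which underlies the quaternary Preparata codes \cite{HKCSS}. We describe it in coordinates.

Let $q$ be an odd power of $2$, and let $\Gamma$ be the abelian group on $\F_2\times\F_q\times\F_q$ with addition
\[
(e,u,v)+(e',u',v')=(e+e',\,u+u',\,v+v'+uu').
\]
Put $Y=\{(e,u,eu^2):e\in\F_2,\ u\in\F_q\}$ and $\Gamma^*=\{(e,u,v)\in\Gamma:u\ne0\}$. Thus $|Y|=2q$ and $|\Gamma|=2q^2$.

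\begin{lemma}\label{lem:seed}
Each element of $\Gamma^*$ is the sum of exactly one unordered pair of elements of $Y$, and these two elements are distinct.
\end{lemma}
\begin{proof}
We solve $(e_1,u_1,e_1u_1^2)+(e_2,u_2,e_2u_2^2)=(e,u,v)$. Since $u_1+u_2=u\ne0$, the summands are distinct. If $e=1$, order them so that $e_1=1$ and $e_2=0$. The last coordinate then reads $v=u_1^2+u_1u_2=u_1u$, which determines $u_1$. If $e=0$, then $e_1=e_2$. With $u_1=us$, the last coordinate reads $v/u^2=e_1+s+s^2$. The map $s\mapsto s+s^2$ is two-to-one onto the elements of trace zero, and the trace of $1$ is $1$ by the choice of $q$. Hence $e_1$ is determined, and $s$ is determined up to $s\mapsto s+1$, which exchanges the summands.
\end{proof}

In a high power of $\Gamma$, the representations of a typical element form a large induced matching in a nearly complete bipartite graph. Graphs of this kind were constructed in another way by Alon, Moitra and Sudakov \cite{AMS}. Here, the induced property lets us attach a separate coordinate to each matching, and use that coordinate to assign classes to its edges.

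\begin{lemma}\label{lem:group}
Let $V$ be a finite set, let $J:V\times V\to[g]$ be any map, and let $0<\eta<1/2$. There exist a finite abelian group $H$, a map $\psi_0:H\to[g]$, a set $W_0\subseteq H$ with $|W_0|\le2\eta|H|$, and sets $L^0_v,R^0_v\subseteq H$, $v\in V$, such that
\begin{enumerate}
\item $h\in L^0_v+R^0_{v'}$ whenever $h\notin W_0$ and $\psi_0(h)=J(v,v')$;
\item $|L_v^0|\le a_1$ and $|R_v^0|\le a_2$ for all $v$, where $a_1,a_2>0$ and $a_1a_2\le\dfrac{(1+\eta)^3}{1-\eta}\,\dfrac{|H|}{g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu=|V|$. We take $d$ large, and then $q\ge d/\eta$. The set $D=(\Gamma^*)^d$ contains all but a fraction at most $d/q\le\eta$ of $\Gamma^d$. By Lemma~\ref{lem:seed}, each $\gamma\in D$ has exactly $2^d$ ordered representations $\gamma=y+y'$ with $y,y'\in Y^d$.

For $y\in Y^d$, the set $S(y)=(y+Y^d)\cap D$ has $K=(2q-2)^d$ elements. We claim that
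\begin{equation}
S(y)\cap S(y')=\{y+y'\}\qquad\text{whenever }y+y'\in D.
\label{eq:induced}
\end{equation}
Indeed, let $\gamma$ lie in the intersection. For each $i$, the unique pair with sum $\gamma_i$ contains both $y_i$ and $y_i'$. These are distinct, so $\gamma_i=y_i+y_i'$.

\emph{Labels.} Choose two maps $\alpha,\beta:Y^d\to V$ independently and uniformly at random, and call $(\alpha(y),\beta(y'))$ the type of $(y,y')$. The representations of a given $\gamma\in D$ have distinct first entries and distinct second entries. Their types are therefore independent and uniform on $V\times V$. Call $\gamma\in D$ \emph{rich} if it has at least
\[
b=\lceil(1-\eta)2^d/\nu^2\rceil
\]
representations of every type. By Chebyshev's inequality, $\gamma$ fails to be rich with probability at most $\nu^4/(\eta^22^d)$. Similarly, some fiber of $\alpha$ or $\beta$ has more than $(1+\eta)(2q)^d/\nu$ elements with probability at most $2\nu^2/(\eta^22^d)$. Neither bound depends on $q$. For large $d$, Markov's inequality thus gives $\alpha,\beta$ for which no fiber is that large and all but a fraction $\eta$ of $D$ is rich. We fix such maps.

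\emph{The group.} Take a prime $p>|D|$ so large that $\lambda=\lceil p/(gb)\rceil$ satisfies $gb\lambda\le(1+\eta)p$. Identify $\F_p$ with $[p]$, and set $H=\Gamma^d\times\F_p^D$. Let $W_0$ consist of the points $(\gamma,z)$ for which $\gamma$ is not a rich element of $D$. Then $|W_0|\le2\eta|H|$. Define $\psi_0=0$ on $W_0$, and elsewhere
\[
\psi_0(\gamma,z)=\lfloor z_\gamma/(b\lambda)\rfloor\in[g].
\]

\emph{The blocks.} For each rich $\gamma$ and each type $(v,v')$, select $b$ representations of $\gamma$ of that type and number them by $i\in[b]$. If $(y,y')$ is the $i$th one, put
\[
\theta(y',\gamma)=(J(v,v')\,b+i)\lambda .
\]
There is no conflict, since $y'$ and $\gamma$ determine $y$. All other values of $\theta$ are set to zero. Fix distinct points $\xi_\kappa\in\F_p$, $\kappa\in D$, and define the following subsets of $H$.
\begin{itemize}
\item $L(y)$ consists of the points $(y,z)$ with $z_\kappa=0$ for $\kappa\in S(y)$ and $z_\kappa=F(\xi_\kappa)$ for $\kappa\notin S(y)$, where $F$ ranges over the polynomials over $\F_p$ of degree less than $K-1$.
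\item $R(y')$ consists of the points $(y',z)$ for which there is an $s\in[\lambda]$ with $z_\kappa=\theta(y',\kappa)+s$ for all $\kappa\in S(y')$. The other coordinates are free.
\end{itemize}
Let $L^0_v$ be the union of the $L(y)$ with $\alpha(y)=v$, and let $R^0_v$ be the union of the $R(y')$ with $\beta(y')=v$. Their sizes are at most
\[
a_1=\frac{(1+\eta)(2q)^d}{\nu}\,p^{K-1},\qquad
a_2=\frac{(1+\eta)(2q)^d}{\nu}\,\lambda p^{|D|-K}.
\]
Since $(2q)^{2d}=2^d|\Gamma|^d$, we obtain
\[
a_1a_2=(1+\eta)^2\,\frac{2^d}{\nu^2}\,\frac{\lambda}{p}\,|H|
\le(1+\eta)^3\,\frac{2^d}{\nu^2b}\,\frac{|H|}{g},
\]
which gives the second property.

\emph{Covering.} Let $\gamma$ be rich and $\psi_0(\gamma,z)=J(v,v')$. Then $z_\gamma=(J(v,v')b+i)\lambda+s$ for some $i\in[b]$ and $s\in[\lambda]$. Let $(y,y')$ be the $i$th selected representation of $\gamma$ of type $(v,v')$, so that $z_\gamma=\theta(y',\gamma)+s$. By (\ref{eq:induced}), none of the $K-1$ elements $\kappa\in S(y')\setminus\{\gamma\}$ lies in $S(y)$. By interpolation, we can choose $F$ with $F(\xi_\kappa)=z_\kappa-\theta(y',\kappa)-s$ for all of them. The corresponding point of $L(y)$ has coordinate $0$ at $\gamma$. Subtracting it from $(\gamma,z)$ therefore leaves a point of $R(y')$. This proves the first property.
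\end{proof}

We next pass to a cyclic group, equalize the sizes of the two families and remove the exceptional set.

\begin{proposition}\label{prop:sum}
Let $V$ be a finite set, let $J:V\times V\to[g]$ be any map, and let $\eps>0$. There exist $n\ge g$, a map $\psi:\Z_n\to[g]$ and sets $L_v,R_v\subseteq\Z_n$ of size at most $(1+\eps)\sqrt{n/g}$, such that $h\in L_v+R_{v'}$ whenever $\psi(h)=J(v,v')$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:group} with a small $\eta$, and write $H=\Z_{m_1}\times\dots\times\Z_{m_s}$. Let $B$ be a large multiple of $|H|$, and let $n_0=B^s$. Lift each element of $L_v^0$ to its representative in $\prod_i[m_i]\subseteq\Z^s$. Lift each element of $R_v^0$ to all of its representatives in $\prod_i\{-m_i,\dots,B-1\}$. There are $\prod_i(B/m_i+1)\le(1+\eta)n_0/|H|$ of these. If $z\in[B]^s$ reduces to an element of $L_v^0+R_{v'}^0$, then $z$ is the sum of two such lifts.

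Now apply the additive map $z\mapsto\sum_iz_iB^{i-1}$, which sends $[B]^s$ bijectively onto $[n_0]$. The lifts become sets of integers $L_v^1$ and $R_v^1$, of sizes at most $a_1$ and $a_2'=(1+\eta)a_2n_0/|H|$. The map $\psi_0$ and the set $W_0$ become a map $\psi_1:[n_0]\to[g]$ and a set $W_1\subseteq[n_0]$ with $|W_1|\le2\eta n_0$. Every $h\in[n_0]\setminus W_1$ with $\psi_1(h)=J(v,v')$ lies in $L_v^1+R_{v'}^1$, where the sum is taken in $\Z$.

Let $n=n_0n_1$ with $n_1\to\infty$, and put $\psi(h)=\psi_1(h\bmod n_0)$. For $c>0$, the sets
\[
U(c)=\big[\lceil c\sqrt{n_1}\,\rceil\big],\qquad
U'(c)=\lceil c\sqrt{n_1}\,\rceil\cdot\big[\lceil\sqrt{n_1}/c\rceil\big]
\]
satisfy $U(c)+U'(c)\supseteq[n_1]$. With $c_1=\sqrt{a_2'/a_1}$ and $c_2=\sqrt{2\eta n_0}$, define modulo $n$
\[
L_v=\big(L_v^1+n_0U(c_1)\big)\cup n_0U(c_2),\qquad
R_v=\big(R_v^1+n_0U'(c_1)\big)\cup\big(W_1+n_0U'(c_2)\big).
\]
The second parts cover every $h$ with $h\bmod n_0\in W_1$, and the first parts cover the other required elements. Each set has size at most
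\[
(1+o(1))\Big(\sqrt{a_1a_2'n_1}+\sqrt{2\eta n}\Big)
\le(1+o(1))\Big(\frac{(1+\eta)^2}{\sqrt{1-\eta}}+\sqrt{2\eta g}\Big)\sqrt{n/g}.
\]
It suffices to choose $\eta$ small in terms of $\eps$ and $g$.
\end{proof}

\subsection{One Family of Blocks: Prescribed Differences}

Simply joining the two families would waste the differences inside each of them. We use instead $r$ families, with $r$ large. Family $a$ plays the role of $L$ toward the families $b>a$ and the role of $R$ toward the families $b<a$. A Singer set assigns a different residue class of lags to each pair of families, as in the product constructions of \cite{RR,Leech}. Family $a$ consists of arithmetic progressions with a prime step $p_a$, so that two families interact as in coprime sampling \cite{coprime}.

The following lemma shows that the offset of one progression can encode a separate label for each of the other families. We denote by $\bar p_{b,a}$ an inverse of $p_b$ modulo $p_a$, and by $\|\cdot\|$ the distance to the nearest integer.

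\begin{lemma}\label{lem:primes}
Let $r\ge2$ and $0<\delta<1/2$. For every sufficiently large $Q$, there are distinct primes $p_1,\dots,p_r\in[Q,(1+\delta)Q]$ with the following property. For each $a$ and all real numbers $(\xi_b)_{b\ne a}$, some integer $o$ satisfies $\|o\,\bar p_{b,a}/p_a-\xi_b\|\le\delta$ for all $b\ne a$.
\end{lemma}
\begin{proof}
Fix a real trigonometric polynomial $T$ on $(\R/\Z)^{r-1}$ that has positive mean and is negative outside $[-\delta,\delta]^{r-1}$. It exists by uniform approximation of a continuous function that has positive mean and equals $-1$ outside that cube.

Draw $p_1,\dots,p_r$ independently and uniformly from the primes in $[Q,(1+\delta)Q]$. By the prime number theorem, the number of these primes tends to infinity. We claim that, with probability tending to one, the $p_a$ are distinct and
\begin{equation}
\sum_{b\ne a}k_b\,\bar p_{b,a}\not\equiv0\pmod{p_a}
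\label{eq:norel}
\end{equation}
for every $a$ and every nonzero frequency $(k_b)$ of $T$. To see this, pick $b$ with $k_b\ne0$ and condition on the other primes. For large $Q$, $k_b$ is invertible modulo $p_a$, so failure of (\ref{eq:norel}) determines $p_b$ modulo $p_a$. The interval is shorter than $p_a$, so at most one choice of $p_b$ fails. A union bound proves the claim.

By (\ref{eq:norel}), the average of $T\big((o\,\bar p_{b,a}/p_a-\xi_b)_{b\ne a}\big)$ over $o\in[p_a]$ equals the mean of $T$. Some term is therefore positive.
\end{proof}

\begin{proposition}\label{prop:diff}
Let $V$ be a finite set with integer positions $(x_v)_{v\in V}$, not necessarily distinct. Let $J:V\times V\to[g]$ be symmetric, and let $\eps>0$. For every sufficiently large real $\ell$, there exist sets $A_v\subseteq\Z$ and maps $\tau:\Z\to\Z$ and $\Psi:\Z\to[g]$ such that
\begin{enumerate}
\item $|A_v|\le(1+\eps)\sqrt{\ell/g}$ and $A_v\subseteq[(x_v-2)\ell,(x_v+2)\ell]$;
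\item $|\tau(t)-t/\ell|\le2$ for all $t$;
\item $t\in A_v-A_{v'}$ whenever $x_v-x_{v'}=\tau(t)$ and $J(v,v')=\Psi(t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We choose a small $\eta>0$, then a large $r$, then a small $\delta>0$, and finally let $\ell\to\infty$.

Take $n,\psi,L_v,R_v$ from Proposition~\ref{prop:sum} with accuracy $\eta$, and let $c=\lfloor(1+\eta)\sqrt{n/g}\rfloor$. Adding or repeating elements if necessary, list $L_v$ as $(\lambda_{v,i})_{i\in[c]}$ and $R_v$ as $(\rho_{v,i})_{i\in[c]}$.

Let $r-1$ be a prime and $m=r^2-r+1$. By Singer's theorem \cite{Singer}, there are $s_1,\dots,s_r\in[m]$ such that each nonzero residue modulo $m$ equals $s_a-s_b$ for exactly one ordered pair $(a,b)$. Put $\ell'=\ell/m$, and take the primes of Lemma~\ref{lem:primes} with $Q=\sqrt{n\ell'}$.

\emph{The blocks.} For each $v\in V$, $i\in[c]$ and $1\le a\le r$, choose an integer $o=o(v,i,a)$ such that
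\begin{equation}
\Big\|\frac{o\,\bar p_{b,a}}{p_a}-\frac{x_v-\lambda_{v,i}}{n}\Big\|\le\delta\quad(b>a),\qquad
\Big\|\frac{o\,\bar p_{b,a}}{p_a}+\frac{\rho_{v,i}}{n}\Big\|\le\delta\quad(b<a).
\label{eq:offset}
\end{equation}
Define the progression
\[
P(v,i,a)=\big\{u\in\Z:\ u\equiv o(v,i,a)\ (\mathrm{mod}\ p_a),\ \ x_v-\eta\le u/\ell'\le x_v+1+\eta\big\}.
\]
It has at most $(1+2\eta)\sqrt{\ell'/n}+1$ elements. By Lemma~\ref{lem:patch}, there is a set $Z\subseteq\{0,\dots,\lceil\ell'\rceil\}\subseteq Z-Z$ with $|Z|\le2\sqrt{\ell'}+O(1)$. Put
\[
A_v=\bigcup_{i,a}\big(m\,P(v,i,a)+s_a\big)\ \cup\ m\big(\lfloor x_v\ell'\rfloor+Z\big).
\]
For large $\ell$, this set lies in the stated interval, and
\[
|A_v|\le\Big((1+\eta)(1+2\eta)\frac{r}{\sqrt m}+2\sqrt{\frac gm}\,\Big)\sqrt{\frac\ell g}+O(1).
\]
Since $r/\sqrt m\to1$ as $r\to\infty$, the first property holds. We define $\tau$ and $\Psi$ in three cases.

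\emph{Case 1: $t=mt'+s_a-s_b$ with $a<b$.} Write
\[
\frac{t'\,\bar p_{a,b}}{p_b}\equiv\frac{h+\phi}{n}\pmod 1,\qquad h\in[n],\quad\phi\in[0,1).
\]
Set $\Psi(t)=\psi(h)$ and $\tau(t)=\lceil t'/\ell'-\phi\rceil$. These depend on $t$ only, and $|\tau(t)-t/\ell|\le1+m/\ell\le2$.

Suppose that $x_v-x_{v'}=\tau(t)$ and $J(v,v')=\Psi(t)$. By Proposition~\ref{prop:sum}, $h\equiv\lambda_{v,i}+\rho_{v',i'}\pmod n$ for some $i,i'$. Let $o=o(v,i,a)$ and $o'=o(v',i',b)$. By the Chinese remainder theorem, a real number $u$ is an integer solution of
\begin{equation}
u\equiv o\pmod{p_a},\qquad u-t'\equiv o'\pmod{p_b}
\label{eq:crt}
\end{equation}
if and only if
\[
\frac{u}{p_ap_b}\equiv\frac{o\,\bar p_{b,a}}{p_a}+\frac{(o'+t')\,\bar p_{a,b}}{p_b}\pmod1 .
\]
By (\ref{eq:offset}), for some $e$ with $|e|\le2n\delta$, the right side is congruent to
\[
\frac{x_v-\lambda_{v,i}-\rho_{v',i'}+h+\phi+e}{n}\equiv\frac{x_v+\phi+e}{n}\pmod 1.
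\]
Hence $u=p_ap_b(x_v+\phi+e)/n$ solves (\ref{eq:crt}). Now $1\le p_ap_b/(n\ell')\le(1+\delta)^2$. If $\delta$ is small in terms of $\eta$, $n$ and $\max_v|x_v|$, it follows that, for some $e'$ with $|e'|\le\eta$,
\[
\frac u{\ell'}=x_v+\phi+e',\qquad
\frac{u-t'}{\ell'}=x_{v'}+\Big(\tau(t)+\phi-\frac{t'}{\ell'}\Big)+e'.
\]
The term in parentheses lies in $[0,1)$. Thus $u\in P(v,i,a)$ and $u-t'\in P(v',i',b)$, and
\[
t=(mu+s_a)-\big(m(u-t')+s_b\big)\in A_v-A_{v'}.
\]

\emph{Case 2: $t\equiv s_a-s_b\pmod m$ with $a>b$.} Then $-t$ falls under Case 1. Set $\tau(t)=-\tau(-t)$ and $\Psi(t)=\Psi(-t)$. Since $J$ is symmetric, the claim follows by exchanging $v$ and $v'$.

\emph{Case 3: $t=mt'$.} Set $\tau(t)=\lfloor t'/\ell'\rfloor$ and $\Psi(t)=0$. If $x_v-x_{v'}=\tau(t)$, then the integer $t'-\lfloor x_v\ell'\rfloor+\lfloor x_{v'}\ell'\rfloor$ lies strictly between $-1$ and $\ell'+1$. It therefore belongs to $Z-Z$, and $t\in A_v-A_{v'}$.
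\end{proof}

\subsection{From a Density to a Pattern}

We now distribute the blocks according to a density $w$. Where $R_w>1$, all lags can be covered. Where $R_w$ is smaller, a prescribed share of the classes can be covered. The digital model needs only the first statement, in dimension one. The analog model needs the second, in higher dimension.

\begin{theorem}\label{thm:round}
Let $w\ge0$ be continuous and compactly supported on $\R^k$. Let $K_1,\dots,K_s\subseteq\R^k$ be compact sets such that the $2s$ sets $\pm K_i$ are pairwise disjoint. For each $i$, let $j_i\in\{1,\dots,k\}$, and let $I_i\subseteq[0,1)$ be an interval whose length satisfies $|I_i|<R_w(z)$ for all $z\in K_i$. Let $\eps>0$.

If the real numbers $B_1,\dots,B_k$ are all sufficiently large, then there exist a set $A\subseteq\Z^k$ and maps $\Phi_1,\dots,\Phi_k:\Z\to[0,1)$ with the following properties, where $\hat t=(t_1/B_1,\dots,t_k/B_k)$:
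\begin{enumerate}
\item $|A|\le\big(\int w+\eps\big)\sqrt{B_1\cdots B_k}$;
\item for each $a\in A$, the point $\hat a$ is within $\eps$ of the support of $w$ in the maximum norm;
\item a vector $t\in\Z^k$ belongs to $A-A$ whenever, for some $i$, $\hat t\in K_i$ and $\Phi_{j_i}(t_{j_i})\in I_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
For an integer $n$, let $T_i$ be the set of points of $\Z^k$ within distance $2$ of $nK_i$ in the maximum norm. By compactness and uniform continuity, we can fix $n>2/\eps$ such that the sets $\pm T_i$ are pairwise disjoint and
\begin{equation}
\frac1{n^k}\sum_{x\in\Z^k}w\Big(\frac xn\Big)<\int w+\frac\eps2,\qquad
\frac1{n^k}\sum_{x\in\Z^k}w\Big(\frac{x+\tau}n\Big)w\Big(\frac xn\Big)>|I_i|\quad(\tau\in T_i).
\label{eq:riemann}
\end{equation}

Let $V$ contain $\lfloor(g/n)^{k/2}w(x/n)\rfloor$ elements $v$ with position $x_v=x$, for each $x\in\Z^k$. As $g\to\infty$, the number of pairs $(v,v')$ with $x_v-x_{v'}=\tau$, divided by $g^k$, tends to the second Riemann sum in (\ref{eq:riemann}). Fix $g$ so large that this number is at least $(|I_i|g+1)g^{k-1}$ for all $i$ and $\tau\in T_i$. That is at least the size of
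\[
\Sigma_i=\{\sigma\in[g]^k:\sigma_{j_i}/g\in I_i\}.
\]
We can therefore define $J:V\times V\to[g]^k$ so that, for every $i$, $\tau\in T_i$ and $\sigma\in\Sigma_i$, some pair satisfies
\begin{equation}
x_v-x_{v'}=\tau,\qquad J(v,v')=\sigma.
\label{eq:assign}
\end{equation}
The reversed pair has its difference in $-T_i$, where nothing is required. Hence $J$ can be taken symmetric.

For each $j$, apply Proposition~\ref{prop:diff} to the $j$th coordinates of the positions and of $J$, with $\ell=B_j/n$ and a small accuracy $\eta$. This gives sets $A_v^{(j)}$ and maps $\tau_j,\Psi_j$. Put
\[
A=\bigcup_{v\in V}A_v^{(1)}\times\dots\times A_v^{(k)},\qquad\Phi_j=\Psi_j/g.
\]
Then $|A|\le(1+\eta)^k|V|(ng)^{-k/2}\sqrt{B_1\cdots B_k}$, and the first property follows from (\ref{eq:riemann}) for small $\eta$. If $a$ lies in the product indexed by $v$, then $\hat a$ is within $2/n$ of $x_v/n$, which gives the second property. Finally, let $t$ be as in the third property. Then $\tau=(\tau_j(t_j))_j$ lies in $T_i$ and $\sigma=(\Psi_j(t_j))_j$ lies in $\Sigma_i$. For the pair in (\ref{eq:assign}), Proposition~\ref{prop:diff} gives $t_j\in A_v^{(j)}-A_{v'}^{(j)}$ for every $j$. Thus $t\in A-A$.
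\end{proof}

\section{Minimal Sampling Rates}
\label{sec:rate}

\subsection{Digital Model - Toeplitz Covariance}

\begin{theorem}\label{thm:r}
As $N\to\infty$, $M_r(N)=(c_r+o(1))\sqrt N$.
\end{theorem}
\begin{proof}
The lower bound is a compactness argument, which also appears in \cite{CG}. For a minimal ruler $A$, let $\mu_N$ put mass $N^{-1/2}$ at each point of $A/N\subseteq[0,1]$. The total masses are bounded by Lemma~\ref{lem:patch}. The measure $\mu_N\star\mu_N$ has mass at least $1/N$ at each point $t/N$ with $|t|\le N$. Every weak limit point of $(\mu_N)$ is therefore admissible, and $\liminf M_r(N)/\sqrt N\ge c_r$.

For the upper bound, let $\mu$ be admissible and supported in $[0,1]$, and let $0<\delta<1/5$. Let $\kappa$ be a continuous probability density supported in $[0,\delta]$, and put $w=(1+\delta)\,\mu*\kappa$. Then $w$ is continuous and supported in $[0,1+\delta]$. For $|z|\le1-\delta$,
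\begin{equation}
R_w(z)=(1+\delta)^2\int R_\kappa(z-y)\,\mathrm d(\mu\star\mu)(y)\ge(1+\delta)^2\int_{-1}^1R_\kappa(z-y)\,\mathrm dy=(1+\delta)^2.
\label{eq:smooth}
\end{equation}
Apply Theorem~\ref{thm:round} with $k=s=1$, $K_1=[\delta,1-\delta]$, $I_1=[0,1)$, $\eps=\delta$ and $B_1=N/(1+3\delta)$. The resulting set lies in $[-\delta B_1,(1+2\delta)B_1]$, so an integer translate of it lies in $[N+1]$. It realizes every lag between $\delta N$ and $(1-4\delta)N$. The other lags form two intervals with at most $5\delta N+2$ elements in total. Covering them by Lemma~\ref{lem:patch}, we get
\[
M_r(N)\le\Big((1+\delta)\mu(\R)+\delta+2\sqrt{5\delta}\Big)\sqrt N+O(1).
\]
Let $N\to\infty$, then $\delta\to0$, and take the infimum over $\mu$.
\end{proof}

The minimal sampling rate in this model is thus $(c_r+o(1))f_{\rm Nyq}/\sqrt N$. At that rate, each value $r_x[t]$ is read directly from an entry of the covariance matrix of the samples.

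\subsection{Digital Model - Banded Covariance}

\begin{theorem}\label{thm:u}
As $N\to\infty$, $M_u(N)=(c_u+o(1))\sqrt N$.
\end{theorem}
\begin{proof}
The lower bound is as in \cite{Kravitz}. Given a pattern $A$, let $w$ equal $\sqrt N$ on the intervals $[a/N,(a+1)/N)$, $a\in A$, and zero elsewhere. Then $R_w(t/N)$ is the number of representations of $t$ in $A-A$, and $R_w$ is linear between these points. Hence $R_w\ge1$ on $[-1,1]$, and $c_u\le\int w=|A|/\sqrt N$.

For the upper bound, let $\mu$ be admissible and let $\mu_T$ be its restriction to $[-T,T]$. With $\kappa$ as above, $w=(1+\delta)\,\mu_T*\kappa$ is continuous and compactly supported. As $T\to\infty$, $\mu_T\star\mu_T$ tends to $\mu\star\mu$ in total variation. Since $R_\kappa$ is bounded, (\ref{eq:smooth}) shows that $R_w>1$ on $[\delta,1-\delta]$ for large $T$. We apply Theorem~\ref{thm:round} as before, now with $B_1=N$, and cover the remaining $O(\delta N)$ lags by Lemma~\ref{lem:patch}.
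\end{proof}

The step functions in this proof show that $c_u$ is unchanged if (\ref{eq:const}) is restricted to densities. It therefore equals the constant that Kravitz \cite{Kravitz} obtained in the limit of large multiplicity.

\subsection{Analog Model}

Modulo $N$, the ideal density is uniform. A residue $t$ can be realized either as $t$ or as $t-N$, and neither option has enough pairs on its own. The two must therefore cover complementary classes. However, the classes of $t$ and $t-N$ in Theorem~\ref{thm:round} are unrelated. We overcome this by expanding $t$ in $k$ digits. Almost every $t$ has two consecutive small digits, at which a carry is rare. If we discard the representations with a carry at either place, then all the others share one digit, and that digit can decide among them.

\begin{theorem}\label{thm:c}
As $N\to\infty$ through all integers, $M_c(N)=(1+o(1))\sqrt N$.
\end{theorem}
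\begin{proof}
The bound $M_c(N)\ge\sqrt N$ follows by counting pairs. For the upper bound, fix $0<\delta<1/2$ and an even $k$ with $(1-\delta^2)^{k/2}\le\delta^2$. Let $w\ge0$ be continuous and compactly supported on $\R^k$, with $w\ge1+2\delta$ on $[0,1]^k$ and $\int w\le1+3\delta$. For $z\in(0,1)^k$ and $\omega\in\{0,1\}^k$,
\begin{equation}
R_w(z-\omega)\ge(1+2\delta)^2\prod_{j=1}^kz_j^{\omega_j}(1-z_j)^{1-\omega_j}>0.
\label{eq:tent}
\end{equation}

\emph{Sharing the classes.} Call an even index $j$ a \emph{pivot} of $z$ if $z_{j-1},z_j<\delta$, and let $\Omega_j=\{\omega\in\{0,1\}^k:\omega_{j-1}=\omega_j=0\}$. If $j$ is a pivot of $z$, then (\ref{eq:tent}) gives
\begin{equation}
\sum_{\omega\in\Omega_j}R_w(z-\omega)\ge(1+2\delta)^2(1-\delta)^2>1.
\label{eq:pivot}
\end{equation}
The points of $X=(0,1)^{k-1}\times(0,1/2)$ without a pivot have volume at most $(1-\delta^2)^{k/2}\le\delta^2$.

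Divide $X$ into small equal open cubes, up to a null set, and keep those that contain a point with a pivot. Inside each kept cube, choose a closed cube $C$, and a closed cube $C'$ in the interior of $C$. Do this so that the cubes $C'$ cover all of $X$ except for a volume of at most $2\delta^2$. If the division is fine enough, then (\ref{eq:pivot}) and the uniform continuity of $R_w$ provide, for each $C$, an even index $j(C)$ with
\[
\sum_{\omega\in\Omega_{j(C)}}\ \min_{C-\omega}R_w>1.
\]
We can thus partition $[0,1)$ into intervals $I_{C,\omega}$, $\omega\in\Omega_{j(C)}$, with $|I_{C,\omega}|<\min_{C-\omega}R_w$.

The sets $C-\omega$ are pairwise disjoint. Their last coordinates lie in $(0,1/2)$ modulo $1$, so they are also disjoint from all of their negatives. Theorem~\ref{thm:round} therefore applies to the sets $C-\omega$, the indices $j(C)$ and the intervals $I_{C,\omega}$, with $\eps=\delta$.

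\emph{Digits.} Fix a large integer $B$, and put
\[
B_2=\dots=B_k=B,\qquad B_1=\lceil N/B^{k-1}\rceil,\qquad\rho=B_1\cdots B_k-N\in[B^{k-1}].
\]
For large $N$, let $A$ and $\Phi_j$ be given by Theorem~\ref{thm:round}. The additive map
\[
\pi(t)=t_1+B_1t_2+B_1B_2t_3+\dots+B_1\cdots B_{k-1}t_k
\]
is a bijection from $\prod_j[B_j]$ onto $[N+\rho]$. For $t$ in this box and $\omega\in\{0,1\}^k$, define $t^\omega\in\Z^k$ by
\[
t_1^\omega=t_1-\omega_1B_1+\omega_k\rho,\qquad
t_j^\omega=t_j-\omega_jB_j+\omega_{j-1}\quad(j\ge2).
\]
The carries cancel, so that $\pi(t^\omega)=\pi(t)-\omega_kN$. Moreover, $\widehat{t^\omega}$ differs from $\hat t-\omega$ by at most $\max(1/B,\rho/B_1)$ in each coordinate.

Suppose that $\hat t\in C'$, and let $j=j(C)$. Choose $\omega\in\Omega_j$ with $\Phi_j(t_j)\in I_{C,\omega}$. Since $\omega_{j-1}=\omega_j=0$, we have $t_j^\omega=t_j$. If $B$ is large and $N$ is large in terms of $B$, then also $\widehat{t^\omega}\in C-\omega$. Hence $t^\omega\in A-A$, and $\pi(t)$ is a difference of two elements of $\pi(A)$ modulo $N$.

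\emph{Remaining lags.} By symmetry, it suffices to realize the integers in $[0,N/2]$ modulo $N$. Their digit vectors have $\hat t$ in the closure of $X$. For large $B$ and $N$, at most $3\delta^2N$ of them have $\hat t$ outside all the cubes $C'$. For each of the $B^{k-1}$ values of $(t_2,\dots,t_k)$, these exceptions form a bounded number of intervals. The total number of intervals is thus bounded independently of $N$, and Lemma~\ref{lem:patch} covers them with $4\delta\sqrt N+O(1)$ points. Altogether,
\[
M_c(N)\le(1+4\delta)\sqrt{N+\rho}+4\delta\sqrt N+O(1)=(1+8\delta)\sqrt N+O(1).
\]
Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

For channels of rate $f_s=f_{\rm Nyq}/N$, the minimal total rate of a multicoset sampler is therefore $(1+o(1))\sqrt{f_{\rm Nyq}f_s}$. The power spectrum is recovered at that rate by an inverse DFT of (\ref{eq:cross}).

\section{Numerical Results}
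\label{sec:num}

\subsection{Values of the constants}

The Fourier argument of \cite{RR,Leech} applies to measures \cite{BT,CG}. If $\mu$ is admissible, then $\mu\star\mu$ is Lebesgue measure on $[-1,1]$ plus a positive measure of mass $\mu(\R)^2-2$. Hence, for every $\xi\ne0$,
\[
0\le\Big|\int e^{-\mathrm j\xi x}\,\mathrm d\mu(x)\Big|^2\le\frac{2\sin\xi}{\xi}+\mu(\R)^2-2.
\]
Taking $\xi=4.4934$ gives $c_u^2>2.4344$. In the other direction, Chen and Gu \cite[Sec.~5.2]{CG} exhibit an admissible measure supported in $[0,1]$ whose squared mass is less than $2.436778$. It consists of a point mass and a piecewise polynomial density, and is certified by computer in exact arithmetic. Therefore
\[
1.5602<c_u\le c_r<1.5611.
\]
By Theorem~\ref{thm:r}, the redundancy $M_r(M_r-1)/(2N)$ of minimum redundancy linear arrays tends to $c_r^2/2$, which lies between $1.2172$ and $1.2184$. For Wichmann's arrays, the corresponding limit is $1.5$.

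\subsection{A bound that can be checked by hand}

The improvement over earlier constructions does not depend on the certificate in \cite{CG}. We give a simpler measure of the same general shape, which shows that $c_r<1.573$. On $[0,1]$, let
\[
p(x)=-0.12+2.2x+5.05x^2-7.16x^3+2.2x^4,\qquad e(x)=\max(0.12-2.2x,\,0),
\]
and extend both functions by zero. Since $5.05-7.16x+2.2x^2>0$ on $[0,1]$, the function $w=p+e$ is nonnegative. Its integral is less than $1.3167$.

Expanding $p=w-e$ gives $R_p\le R_w+R_e$. For $t\in[0,1]$, we have $R_e(t)\le e(t)\int e\le e(t)$, because $e$ is nonincreasing on $[0,\infty)$. Hence $w+R_w\ge p+R_p$ on $[0,1]$. Direct integration gives
\[
(p+R_p)(1-s)=\sum_{i=0}^9G_i\frac{s^i}{i!},\qquad 0\le s\le1,
\]
with the exact coefficients
\[
(G_i)=(2.17,\ 0.1196,\ -1.7316,\ 13.6882,\ -49.6164,\ 5.0212,\ 314.3616,\ 614.9184,\ -2787.84,\ 2787.84).
\]
By polynomial division, this equals $2.17+s\big((s-0.92)^2u(s)+v(s)\big)$ where, with coefficients rounded to four decimals,
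\begin{align*}
u(s)&=0.1398-0.7190s+0.9672s^2+0.5095s^3+0.0143s^4-0.0550s^5+0.0077s^6,\\
v(s)&=0.0012+0.0001s.
\end{align*}
On $[0,1]$, we have $v>0$ and $u(s)\ge0.139-0.72s+0.96s^2$. The last quadratic is positive, since its discriminant is negative. Thus $w+R_w\ge2.17$ on $[0,1]$.

Let $\mu$ be a unit mass at $0$ plus $w(x)\,\mathrm dx$, all divided by $\sqrt{2.17}$. On $0<|t|<1$, the measure $\mu\star\mu$ has density $(w+R_w)(|t|)/2.17\ge1$. So $\mu$ is admissible, and
\[
c_u\le c_r\le2.3167/\sqrt{2.17}<1.573.
\]

\section{Conclusion}

We determined, to first order, how many Nyquist grid samples are needed to recover the power spectrum of a stationary signal without sparsity assumptions. In the digital model, the answer is given by the continuous relaxation of the covering condition, and is about $1.56\sqrt N$ for both Toeplitz and banded covariances. In the analog model, the counting bound $\sqrt N$ is attained asymptotically for every number of bins. The common reason is that the lags covered by different pairs of blocks can be prescribed independently, at almost no cost.

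We do not have closed forms for $c_r$ and $c_u$, and we do not know whether they are equal. It also remains to find the first length at which Wichmann's rulers can be beaten, and to approach the optimal constants with patterns of practical size.

\begin{thebibliography}{99}

\bibitem{CE}
D.~Cohen and Y.~C. Eldar, ``Sub-Nyquist sampling for power spectrum sensing in cognitive radios: A unified approach,'' arXiv:1308.5149, 2013.

\bibitem{AL}
D.~D. Ariananda and G.~Leus, ``Compressive wideband power spectrum estimation,'' \emph{IEEE Trans. Signal Process.}, vol.~60, pp. 4775--4789, 2012.

\bibitem{YTW}
C.-P. Yen, Y.~Tsai, and X.~Wang, ``Wideband spectrum sensing based on sub-Nyquist sampling,'' \emph{IEEE Trans. Signal Process.}, vol.~61, pp. 3028--3040, 2013.

\bibitem{RLL}
D.~Romero, R.~L\'opez-Valcarce, and G.~Leus, ``Compression limits for random vectors with linearly parameterized second-order statistics,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, pp. 1410--1425, 2015.

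\bibitem{Moffet}
A.~T. Moffet, ``Minimum-redundancy linear arrays,'' \emph{IEEE Trans. Antennas Propag.}, vol.~16, pp. 172--175, 1968.

\bibitem{EG}
P.~Erd\H{o}s and I.~S. G\'al, ``On the representation of $1,2,\dots,N$ by differences,'' \emph{Nederl. Akad. Wetensch. Proc.}, vol.~51, pp. 1155--1158, 1948.

\bibitem{Bloom}
T.~F. Bloom, ``Erd\H{o}s Problem \#170,'' \url{https://www.erdosproblems.com/170}.

\bibitem{Leech}
J.~Leech, ``On the representation of $1,2,\dots,n$ by differences,'' \emph{J. London Math. Soc.}, vol.~31, pp. 160--169, 1956.

\bibitem{Wichmann}
B.~Wichmann, ``A note on restricted difference bases,'' \emph{J. London Math. Soc.}, vol.~38, pp. 465--466, 1963.

\bibitem{Pegg}
E.~Pegg, Jr., ``Hitting all the marks: Exploring new bounds for sparse rulers and a Wolfram Language proof,'' \emph{Wolfram Blog}, Feb. 2020.

\bibitem{RR}
L.~R\'edei and A.~R\'enyi, ``On the representation of the numbers $1,2,\dots,N$ by means of differences,'' \emph{Mat. Sbornik}, vol.~24, pp. 385--389, 1949.

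\bibitem{BT}
A.~Bernshteyn and M.~Tait, ``Improved lower bound for difference bases,'' \emph{J. Number Theory}, vol. 205, pp. 50--58, 2019.

\bibitem{Golay}
M.~J.~E. Golay, ``Notes on the representation of $1,2,\dots,n$ by differences,'' \emph{J. London Math. Soc. (2)}, vol.~4, pp. 729--734, 1972.

\bibitem{GGTW}
B.~Georgiev, J.~G\'omez-Serrano, T.~Tao, and A.~Z. Wagner, ``Mathematical exploration and discovery at scale,'' arXiv:2511.02864, 2025.

\bibitem{Singer}
J.~Singer, ``A theorem in finite projective geometry and some applications to number theory,'' \emph{Trans. Amer. Math. Soc.}, vol.~43, pp. 377--385, 1938.

\bibitem{BG}
T.~Banakh and V.~Gavrylkiv, ``Difference bases in cyclic groups,'' \emph{J. Algebra Appl.}, vol.~18, 2019, arXiv:1702.02631.

\bibitem{BS}
R.~C. Barnard and S.~Steinerberger, ``Three convolution inequalities on the real line with connections to additive combinatorics,'' \emph{J. Number Theory}, vol. 207, pp. 42--55, 2020.

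\bibitem{Kravitz}
N.~Kravitz, ``Generalized difference sets and autocorrelation integrals,'' \emph{Acta Arith.}, vol. 199, 2021, arXiv:2004.06611.

\bibitem{CRV}
J.~Cilleruelo, I.~Ruzsa, and C.~Vinuesa, ``Generalized Sidon sets,'' \emph{Adv. Math.}, vol. 225, pp. 2786--2807, 2010.

\bibitem{CG}
S.~Chen and E.~Gu, ``An improved lower bound for the minimum-autocorrelation constant,'' arXiv:2610.18888, 2026.

\bibitem{nested}
P.~Pal and P.~P. Vaidyanathan, ``Nested arrays: A novel approach to array processing with enhanced degrees of freedom,'' \emph{IEEE Trans. Signal Process.}, vol.~58, pp. 4167--4181, 2010.

\bibitem{HKCSS}
A.~R. Hammons, P.~V. Kumar, A.~R. Calderbank, N.~J.~A. Sloane, and P.~Sol\'e, ``The $\Z_4$-linearity of Kerdock, Preparata, Goethals, and related codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~40, pp. 301--319, 1994.

\bibitem{AMS}
N.~Alon, A.~Moitra, and B.~Sudakov, ``Nearly complete graphs decomposable into large induced matchings and their applications,'' \emph{J. Eur. Math. Soc.}, vol.~15, pp. 1575--1596, 2013.

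\bibitem{coprime}
P.~P. Vaidyanathan and P.~Pal, ``Sparse sensing with co-prime samplers and arrays,'' \emph{IEEE Trans. Signal Process.}, vol.~59, pp. 573--586, 2011.

\end{thebibliography}

\end{document}
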